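\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Ha}{\mathcal H}
\newcommand{\SSS}{\mathcal S}
\newcommand{\A}{\mathcal A}
\newcommand{\ST}{\mathsf T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}

\begin{document}
\title[Regularity of optimal switching paths]{Regularity of optimal switching paths for the Allen--Cahn action in the sharp interface limit}
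\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the minimizers of the Allen--Cahn action among all paths that join the two pure phases in a given time, on a flat torus of dimension $n+1\ge2$. They describe the most likely way for the stochastic Allen--Cahn equation to switch. We show that they increase strictly in time and that, in every dimension, their sharp interface limits are smooth outside a closed subset of the torus with finite $n$-dimensional Hausdorff measure. Away from this set the interface has multiplicity one, the action density converges to that of the mean curvature flow action, and the evolution solves the fourth order Euler--Lagrange equation derived by Magni and R\"oger. Nothing is assumed about multiplicity, equipartition of energy or symmetry.
\end{abstract}
\maketitle

\section{Introduction}
A bistable system that is driven by weak noise occasionally passes from one stable state to the other. Large deviation theory describes the most likely route of such a transition as the minimizer of an action functional. For the Allen--Cahn equation with a double-well potential $W$, interface thickness $\eps$ and a small additive noise, the action is \cite{FJ,Feng,KORV}
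\begin{equation}\label{eq:action}
\int_0^T\!\!\int\eps\Big(\partial_tu-\Delta u+\frac1{\eps^2}W'(u)\Big)^2dx\,dt .
\end{equation}
The \emph{switching problem} is to minimize \eqref{eq:action} among paths with $u(\cdot,0)=-1$ and $u(\cdot,T)=1$. Numerical minimizers form spatial patterns that become more intricate as $T$ decreases \cite{ERV}.

Kohn, Otto, Reznikoff and Vanden-Eijnden \cite{KORV} proposed that as $\eps\to0$ the problem reduces to one for evolving hypersurfaces $\Gamma_t$, with normal velocity $v$ and mean curvature $H$. For switching paths the reduced action reads
\begin{equation}\label{eq:reduced}
c_0\int_0^T\!\!\int_{\Gamma_t}(v^2+H^2)\,d\Ha^n\,dt\;+\;\text{cost of nucleation and annihilation}.
\end{equation}
In one space dimension the reduction was justified in \cite{KRT,WT}. In dimensions two and three Mugnai and R\"oger \cite{MuR} proved compactness and the lower bound in a class of evolving varifolds, using the theorem of R\"oger and Sch\"atzle \cite{RS}. Bertini, Butt\`a and Pisante \cite{BBP} obtained the corresponding large deviation upper bound. Magni and R\"oger \cite{MaR} studied \eqref{eq:reduced} as a variational problem in its own right. They found minimizers among generalized evolutions, and they showed that \emph{smooth} stationary points satisfy
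\begin{equation}\label{eq:EL}
\partial_tv=\Delta H+H|A|^2-\tfrac12H^3+\tfrac12v^2H .
\end{equation}

These results leave open whether optimal paths in more than one dimension are smooth anywhere, and hence whether \eqref{eq:EL} describes them. We know of no regularity theorem for this problem. The action controls the deviation $v-H$ from mean curvature flow only in $L^2$. This is supercritical in every dimension, so the theory of Brakke \cite{Bra} and its extension to forced flows \cite{KT} do not apply. Minimality is also hard to use, because cutting and pasting an interface creates corners of infinite action.

In this paper we prove partial regularity for the switching problem in all dimensions (Theorem \ref{thm:main}). Every sharp interface limit of optimal paths is a smooth, monotone, multiplicity one solution of \eqref{eq:EL} outside a closed set $K$ in space with $\Ha^n(K)<\infty$. All the action that is not accounted for by the first term in \eqref{eq:reduced} is concentrated on $K$.

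After stating the result in Section \ref{sec:main}, we show in Section \ref{sec:order} that an optimal path also solves two one-sided problems, which are exchanged by time reversal. In one of them corners of one sign are free of charge, in the other those of the opposite sign. This yields comparison inequalities that replace cutting and pasting. It also yields monotonicity in time, so that the time slices calibrate each other, in the way monotone solutions do in \cite{AAC} and mean convex flows do in \cite{Whi}. Section \ref{sec:barriers} contains barrier and clearing-out estimates, based on Ilmanen's monotonicity formula \cite{Ilm}. In Section \ref{sec:flat} we prove an improvement of flatness, with $\partial_t^2h=\Delta^2h$ as the linearized equation. Results of this type for the unforced Allen--Cahn equation are due to Savin \cite{Sav}, Wang \cite{Wang} and Nguyen and Wang \cite{NW}. Smoothness and \eqref{eq:EL} follow in Section \ref{sec:smooth}, and the singular set is estimated in Section \ref{sec:sing}. The appendix collects what we need from geometric measure theory.

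The argument uses that the end states are the pure phases. It does not cover general initial and final data, such as the concentric spheres of \cite{MaR}. It concerns limits of minimizers of \eqref{eq:action}, and we make no claim about arbitrary minimizers of the generalized functional of \cite{MaR}.

\subsection*{General notation}
Let $n\ge1$, let $\TT$ be a flat torus of dimension $n+1$, and let $Q_T=\TT\times(0,T)$. We take $W(s)=\frac12(1-s^2)^2$ and put $G(s)=\int_{-1}^s\sqrt{2W}$ and $c_0=G(1)$. To a function $u$ we associate
\begin{gather*}
e=\frac\eps2|\nabla u|^2+\frac{W(u)}\eps,\qquad \xi=\frac\eps2|\nabla u|^2-\frac{W(u)}\eps,\qquad f=-\eps\Delta u+\frac{W'(u)}\eps,\\
\ST=\eps\nabla u\otimes\nabla u-e\,\Id,\qquad L^\pm u=\partial_tu\pm f/\eps,\qquad E(u)=\int_\TT e\,dx .
\end{gather*}
We write $e(u)$, $\xi(u)$ when the function has to be named. Then
\begin{equation}\label{eq:ident}
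\partial_te=f\,\partial_tu+\dv(\eps\,\partial_tu\nabla u),\qquad \dv\ST=-f\nabla u .
\end{equation}
Points of space-time are $X=(x,t)$. In local coordinates $x=(x',y)\in\R^n\times\R$, and $\nabla'$ is the gradient in $x'$. We set $D_r=\{|x'|<r,\ |t|<r^2\}$ and $Z_r=\{(x',t)\in D_r,\ |y|<r\}$. The congruent cylinder with center $X$ and axis $\nu$ is $Z_r(X,\nu)$. Balls and cylinders are always assumed to be embedded in the torus. Distances and H\"older spaces in space-time are parabolic, and we use the linear parabolic theory as in \cite{Lie}.

\section{Optimal switching paths and the main result}\label{sec:main}
On $\mathcal X=H^1(0,T;L^2(\TT))\cap L^2(0,T;H^2(\TT))\cap L^6(Q_T)$ we consider the functionals $\SSS^\pm(u)=\int_{Q_T}\eps(L^\pm u)^2$. Thus $\SSS^+$ is the action \eqref{eq:action}. For $u\in\mathcal X$ the energy is absolutely continuous in time and
\begin{equation}\label{eq:null}
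\SSS^+(u)-\SSS^-(u)=4E(u(\cdot,T))-4E(u(\cdot,0)).
\end{equation}

\begin{definition}
A \emph{switching path} is a function $u\in\mathcal X$ with $u(\cdot,0)=-1$ and $u(\cdot,T)=1$. It is \emph{optimal} if it minimizes $\SSS^+$ among switching paths. The minimal value is denoted by $m_\eps$.
\end{definition}

Optimal paths exist and take values in $[-1,1]$ (Proposition \ref{prop:mono}). The one-dimensional paths constructed in \cite{KORV} show that $m_\eps$ stays bounded as $\eps\to0$. By \eqref{eq:null} an optimal path satisfies $\int_{Q_T}(\eps(\partial_tu)^2+f^2/\eps)=m_\eps$, and hence $E(u(\cdot,t))\le m_\eps$. So $G(u)$ is bounded in $L^\infty(0,T;BV(\TT))$ and in $C^{1/2}([0,T];L^1(\TT))$. Every sequence of optimal paths with $\eps\to0$ therefore has a subsequence of the following kind.

\begin{definition}
A \emph{sharp interface limit} is a sequence of optimal paths $u_\eps$, $\eps\to0$, such that $G(u_\eps)\to c_0\chi$ in $C^0([0,T];L^1(\TT))$ for a characteristic function $\chi$, and such that
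\[
e(u_\eps)\,dx\,dt\to\mu,\qquad \eps(L^\pm u_\eps)^2\,dx\,dt\to\alpha^\pm
\]
as measures on $\TT\times[0,T]$. The \emph{phase} $\Omega^\pm$ is the set of points in $Q_T$ that have a neighborhood on which $\pm u_\eps\ge\frac12$ for all small $\eps$. The \emph{interface} is $\Gamma=Q_T\setminus(\Omega^+\cup\Omega^-)$, with time slices $\Gamma_t$. For $B\subset\TT$ we put $\bar\alpha(B)=\frac12(\alpha^++\alpha^-)(B\times[0,T])$, so that $\bar\alpha(\TT)=\lim m_\eps$.
\end{definition}

Note that $\Gamma$ includes hidden boundaries, which are not seen by $\chi$. We call $\Gamma$ \emph{smooth} near a point if in suitable coordinates it is the graph $y=h(x',t)$ of a smooth function, with $\Omega^+$ below and $\Omega^-$ above. In that case $v$ and $H$ are the components of the velocity and of the mean curvature vector along the normal that points out of $\Omega^+$. In \eqref{eq:EL}, $A$ is the second fundamental form of $\Gamma_t$, $\Delta$ is its Laplace--Beltrami operator, and $\partial_t$ is the normal time derivative.

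\begin{theorem}\label{thm:main}
Let $n\ge1$ and $T>0$. For every sharp interface limit there is a closed set $K\subset\TT$ with
\[
\Ha^n(K)\le C(n)\lim_{\eps\to0}m_\eps<\infty
\]
such that the following holds in $\mathcal U=(\TT\setminus K)\times(0,T)$.
\begin{enumerate}
\item[(i)] The interface $\Gamma$ is smooth. Every $x\notin K$ has a neighborhood $B$ with $B\times(0,\kappa)\subset\Omega^-$ and $B\times(T-\kappa,T)\subset\Omega^+$ for some $\kappa>0$.
\item[(ii)] The evolution satisfies $v\ge|H|$ and the Euler--Lagrange equation \eqref{eq:EL}.
\item[(iii)] $\mu=c_0(\Ha^n\lfloor\Gamma_t)\otimes dt$ and $\alpha^\pm=(v\mp H)^2\mu$.
\end{enumerate}
Moreover,
\begin{equation}\label{eq:formula}
\lim_{\eps\to0}m_\eps=c_0\int_0^T\!\!\int_{\Gamma_t\setminus K}(v^2+H^2)\,d\Ha^n\,dt+\bar\alpha(K).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:arrival}
There are an open set $O\subset\TT$ of full measure and a smooth function $\tau:O\to(0,T)$ without critical points such that $u_\eps(x,t)\to\operatorname{sign}(t-\tau(x))$ locally uniformly in $\{x\in O,\ 0<t<T,\ t\neq\tau(x)\}$. The level sets of $\tau$ evolve by \eqref{eq:EL}.
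\end{corollary}

\begin{remark}
The set $K$ is never empty, since a compact interface cannot be smooth at its earliest point. The nucleation cost in \eqref{eq:reduced} is an $n$-dimensional area, so the bound on $K$ is the one that the reduced action suggests. For $n=0$ nucleation does take place, at finitely many points \cite{KORV,KRT}. We do not decide whether $\Ha^n(K)>0$ can occur for $n\ge1$.
\end{remark}

Two symmetries will be used throughout. Parabolic rescaling by a factor $1/r$ produces a sharp interface limit on another torus, and multiplies $\mu$ by $r^{-n-2}$ and $\alpha^\pm$ by $r^{-n}$. The \emph{reflection} $Ru(x,t)=-u(x,T-t)$ satisfies $\SSS^+(Ru)=\SSS^-(u)$. It preserves optimality and exchanges $\Omega^+,\alpha^+$ with $\Omega^-,\alpha^-$. Each statement below therefore has a reflected version.

\section{Monotonicity and comparison properties of optimal paths}\label{sec:order}
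In this section $\eps$ is fixed. We recall that for $F\in L^2(Q_T)$ the problem $L^+z=F$, $z(\cdot,0)=-1$ has a unique solution in $\mathcal X$, whose norm is bounded in terms of $\eps$ and $\|F\|_{L^2}$. Since $W''$ is bounded from below, $z$ lies above every weak subsolution with initial values at most $-1$.

\begin{proposition}\label{prop:mono}
Optimal paths exist, and
\begin{equation}\label{eq:relaxed}
m_\eps=\min\{\SSS^+(z):z\in\mathcal X,\ z(\cdot,0)=-1,\ z(\cdot,T)\ge1\}.
\end{equation}
Every optimal path $u$ is smooth in $Q_T$ and satisfies $L^\pm u>0$ there. In particular $|f|<\eps\,\partial_tu$ and $|u|<1$. Moreover,
\begin{equation}\label{eq:Ck}
|\partial_t^j\nabla^ku|\le C(n,j,k)\,\eps^{-2j-k}\qquad\text{for }\eps^2\le t\le T-\eps^2 .
\end{equation}
\end{proposition}

\begin{proof}
The minimum $m'$ on the right of \eqref{eq:relaxed} is attained by the direct method, say at $z$. The reflected path $Rz$ starts below $-1$ and ends at $1$. Let $\tilde z$ solve $L^+\tilde z=L^+Rz$ with $\tilde z(\cdot,0)=-1$. Then $\tilde z\ge Rz$, so $\tilde z$ is admissible in \eqref{eq:relaxed}. By \eqref{eq:null},
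\[
m'\le\SSS^+(\tilde z)=\SSS^-(z)=m'-4E(z(\cdot,T)).
\]
Hence $z(\cdot,T)=1$. This proves the existence of optimal paths and \eqref{eq:relaxed}.

Let $u$ be optimal and $p=L^+u$. The solution with forcing $p_+$ lies above $u$ and is admissible in \eqref{eq:relaxed}. Thus $p\ge0$. By reflection $L^-u\ge0$, so that $\partial_tu\ge0$ and $|u|\le1$. The first variation of $\SSS^+$ gives
\begin{equation}\label{eq:adjoint}
-\partial_tp-\Delta p+\eps^{-2}W''(u)\,p=0 .
\end{equation}
In the variables $(x/\eps,t/\eps^2)$ this equation has a bounded potential. The function $\eps^2p$ has bounded integral over unit cylinders, because $0\le p\le2\partial_tu$ and $|u|\le1$. Interior estimates, applied alternately to \eqref{eq:adjoint} and to $L^+u=p$, give smoothness and \eqref{eq:Ck}.

Suppose that $p$ vanishes at a point $(x_0,t_0)$. Then it vanishes for $t\ge t_0$ by the strong maximum principle, and for $t\le t_0$ by uniqueness for \eqref{eq:adjoint}. This forces $u\equiv-1$, which is false. So $p>0$, and $L^-u>0$ by reflection.
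\end{proof}

\begin{proposition}\label{prop:comp}
Let $u$ be an optimal path.
\begin{enumerate}
\item[(a)] If $Z\Subset Q_T$ is open and $w$ is smooth on $\overline Z$ with $w<u$ on $\partial Z$, then
\[
\int_{Z\cap\{w>u\}}(L^+u)^2\le\int_{Z\cap\{w>u\}}(L^+w)^2 .
\]
\item[(b)] If $0<t<T$ and $w\in H^1(\TT;[-1,1])$ agrees with $u(\cdot,t)$ outside a set $B$, then
\[
E(u(\cdot,t))\le E(w)+\int_{B\times(0,T)}\eps(\partial_tu)^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $F=L^+w$ on $Z\cap\{w>u\}$ and $F=L^+u$ elsewhere. By Kato's inequality, the function that equals $\max(u,w)$ in $Z$ and $u$ outside is a weak subsolution for the forcing $F$. The solution with this forcing is therefore admissible in \eqref{eq:relaxed}, and $\int F^2\ge\int(L^+u)^2$.

(b) Assume first that $u(\cdot,t_1)\le w\le u(\cdot,t_2)$ with $0<t_1<t<t_2<T$. Since $\partial_tu>0$, we have $w(x)=u(x,\sigma(x))$ for a function $\sigma\in H^1(\TT)$ that equals $t$ outside $B$. We integrate the first identity in \eqref{eq:ident} from $t$ to $\sigma(x)$ and use $\nabla w=\nabla u+\partial_tu\nabla\sigma$. This gives
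\[
e(w)=e(u(\cdot,t))+\int_t^\sigma f\,\partial_tu\,ds+\dv\int_t^\sigma\eps\,\partial_tu\nabla u\,ds+\frac\eps2(\partial_tu)^2(\cdot,\sigma)|\nabla\sigma|^2 .
\]
The claim follows on integrating over $\TT$, because $|f|\le\eps\,\partial_tu$. A general $w$ can be truncated between $u(\cdot,t_1)$ and $u(\cdot,t_2)$. This raises its energy by at most $E(u(\cdot,t_1))+E(u(\cdot,t_2))$, which tends to zero as $t_1\to0$ and $t_2\to T$.
\end{proof}

As for the unforced equation \cite{HT}, the tails of the transition layer carry little energy.

\begin{lemma}\label{lem:tail}
Let $u$ be optimal, $0<b\le\frac12$ and $0\le\zeta\in C_c^1(Q_T)$. Then
\[
\int_{\{|u|>1-b\}}\zeta e\le4b\int\zeta e+\int\big(\zeta|f|+\eps|\nabla u||\nabla\zeta|\big).
\]
The last integral is $O(\sqrt\eps)$ as long as $\int_{\spt\zeta}(e+f^2/\eps)$ is bounded.
\end{lemma}

\begin{proof}
Let $\gamma$ be the odd function with $\gamma(s)=-bs/(1-b)$ on $[0,1-b]$ and $\gamma(s)=s-1$ on $[1-b,1]$. Then $\gamma W'\ge0$ on $[-1,1]$, and $\gamma W'\ge W$ where $|s|>1-b$. Multiply the definition of $f$ by $\zeta\gamma(u)$ and integrate by parts.
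\end{proof}

\section{Barriers and clearing-out estimates}\label{sec:barriers}
We now fix a sharp interface limit and write $u=u_\eps$. The first lemma is a local parabolic form of Modica's inequality \cite{Mod85}, close to an estimate of Soner \cite{Son}.

\begin{lemma}\label{lem:grad}
If $|z|<1$ and $L^+z=0$ in $B_R\times(-R^2,0]$, then $\xi(z)(0,0)\le C(n)\,\eps R^{-2}$.
\end{lemma}

\begin{proof}
By scaling let $\eps=1$. Write $z=\tanh r$, $\Phi=|\nabla r|^2-1$ and $N=1+r^2$, and let $\mathcal L=\partial_t-\Delta+4z\nabla r\cdot\nabla$. The equation reads $\partial_tr=\Delta r-2z\Phi$. It implies
\[
\mathcal L\Phi\le-4(1-z^2)|\nabla r|^2\Phi,\qquad \mathcal LN=4rz(2+\Phi)-2|\nabla r|^2\ge(4rz-2)|\nabla r|^2 .
\]
Let $\zeta$ be a standard cut-off function for the cylinder, and consider a positive maximum of $\zeta^2\Phi/N$. At this point $\nabla\log\Phi=\nabla\log N-2\nabla\log\zeta$ and
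\[
0\le\frac{\mathcal L\Phi}\Phi-\frac{\mathcal LN}N+\frac{2\mathcal L\zeta}\zeta+|\nabla\log\Phi|^2-|\nabla\log N|^2+2|\nabla\log\zeta|^2 .
\]
Since $|\nabla\log N|\le|\nabla r|$, we obtain
\[
\Big[4(1-z^2)+\frac{4rz-2}N\Big]|\nabla r|^2\le\frac{C|\nabla r|}{R\zeta}+\frac C{(R\zeta)^2}.
\]
The bracket is positive, because $rz<\frac12$ implies $z^2<\frac12$. It behaves like $4/|r|$ for large $|r|$, so it is at least $cN^{-1/2}$. Hence $\zeta^2\Phi/N\le CR^{-2}$. Finally $\xi=\frac12(1-z^2)^2\Phi$, and $(1-z^2)^2N$ is bounded.
\end{proof}

\begin{lemma}\label{lem:basic}
On compact subsets of $\Omega^\pm$, the function $1\mp u$ and its derivatives are $O(\exp(-c/\eps))$. In particular $\mu$ and $\alpha^\pm$ vanish on $\Omega^+\cup\Omega^-$. Moreover $\xi_+\to0$ in $L^1_\loc(Q_T)$.
\end{lemma}

\begin{proof}
Where $u\ge\frac12$, the inequality $L^+u\ge0$ gives $(\partial_t-\Delta+\eps^{-2})(1-u)\le0$. This yields the exponential decay in $\Omega^+$. The derivatives are estimated by interpolation with \eqref{eq:Ck}, and $\Omega^-$ is treated by reflection.

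Let $\eta>0$. There are $R,\kappa>0$ such that $\eps\xi(x,t)\le\eta$ whenever the mean of $\eps^4(\partial_tu)^2$ over $B_{R\eps}(x)\times(t-\eps^2,t+\eps^2)$ is at most $\kappa$. Otherwise \eqref{eq:Ck} and $|f|\le\eps\,\partial_tu$ would produce, in the variable $x/\eps$, an entire stationary solution with values in $[-1,1]$ and with positive discrepancy at the origin. This is excluded by Lemma \ref{lem:grad} with $R\to\infty$. The set where the mean exceeds $\kappa$ has measure at most $C\eps^3/\kappa$, and $\xi\le C/\eps$ on it. The set $\{|u|\le1-b\}$ has measure at most $C_b\eps$. Using Lemma \ref{lem:tail} on its complement, we find $\limsup\int\xi_+\le C_b\eta+Cb$ on compact sets. Let $\eta\to0$ and then $b\to0$.
\end{proof}

Since $u$ is a supersolution, it can be bounded from below by unforced solutions. Let $U\subset\TT$ be a ball or a cylinder, let $I\subset(0,T)$ be a compact interval, and let $t_*\in I$, possibly depending on $\eps$. The \emph{free solution} $z$ solves $L^+z=0$ in $U$ for $t\in I$, $t>t_*$, with $z=u$ on the parabolic boundary. We have $-1<z\le u$. By \eqref{eq:Ck} and Schauder estimates, $\eps|\nabla z|+\eps^2|\nabla^2z|\le C(n)$ on compact subsets of $U$ for small $\eps$, up to the initial time.

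\begin{lemma}\label{lem:free}
Let $0\le\phi\in C^2(U\times I)$ have compact support in $U\times I$. Assume that at every point of $\spt\phi$ with $t>t_*$ either $e(z)\le C\eps$, or
\begin{equation}\label{eq:sub}
\partial_t\phi\le M:\nabla^2\phi\qquad\text{for all symmetric matrices }0\le M\le\Id .
\end{equation}
Put $J=\int\phi\,e(u)(\cdot,t_*)\,dx$ and fix $\tau>0$. Then for $s\in I$ with $s\ge t_*+\tau$,
\begin{gather}
\int\phi\,e(z)(\cdot,s)\,dx+\int_{t_*}^s\!\!\int\phi\,\eps(\partial_tz)^2\le J+o(1),\label{eq:freeA}\\
\phi(x,s)\le C(n)\,\tau^{-n/2}J+o(1)\qquad\text{whenever }|z(x,s)|\le\tfrac12 .\label{eq:freeB}
\end{gather}
The errors tend to zero as $\eps\to0$, uniformly in $t_*$, $x$ and $s$.
\end{lemma}

\begin{proof}
All quantities refer to $z$. By Lemma \ref{lem:grad}, on $\spt\phi$ we have $\xi_+\le C\beta_\eps(t)$, where $\beta_\eps(t)=\min\{\eps^{-1},\eps/(t-t_*)\}$. The matrix $M=\Id-\eps\nabla z\otimes\nabla z/(e+\xi_+)$ satisfies $0\le M\le\Id$ and $\ST=\xi_+\Id-(e+\xi_+)M$. In both cases of the assumption it follows that
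\begin{equation}\label{eq:err}
e\,\partial_t\phi+\ST:\nabla^2\phi\le C\beta_\eps(t).
\end{equation}
By \eqref{eq:ident}, $\partial_te=-\eps(\partial_tz)^2+\dv\dv\ST$ and $\dv\ST=\eps\,\partial_tz\nabla z$. Since $\int\beta_\eps\,dt\le C\eps|\log\eps|$, this gives \eqref{eq:freeA}.

Let $s'=s+\eps^2$ and $\Psi(\cdot,t)=(4\pi(s'-t))^{-n/2}\exp(-|\cdot-x|^2/4(s'-t))$. As in \cite{Ilm}, we write $-\nabla(\phi\Psi)=-2\phi\nabla\Psi+(\phi\nabla\Psi-\Psi\nabla\phi)$. We complete the square with the first term and integrate the second by parts against $\dv\ST$. The result is
\[
\frac d{dt}\int\phi\Psi e\le\int\Psi\big(e\,\partial_t\phi+\ST:\nabla^2\phi\big)+\int\frac{\phi\Psi\xi}{2(s'-t)} .
\]
Since $\int\Psi\,dx\le C(s'-t)^{1/2}$, by \eqref{eq:err} the right-hand side is at most $C\beta_\eps(t)(s'-t)^{-1/2}$. Its time integral is $o(1)$. If $|z(x,s)|\le\frac12$, then $W(z)\ge c$ on $B_{c\eps}(x)$ at time $s$, so that $\int\phi\Psi e\ge c\,\phi(x,s)-o(1)$ at that time. This proves \eqref{eq:freeB}.
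\end{proof}

\begin{proposition}\label{prop:clear}
There are $a,\eta_0>0$, depending only on $n$, with the following property. If $P=\overline B_r(x_0)\times[t_0-3ar^2,t_0]\subset Q_T$ satisfies $\mu(P)\le\eta_0r^{n+2}$ and $\int_P(1-\chi)\le\eta_0r^{n+3}$, then $B_{r/2}(x_0)\times[t_0,T)\subset\Omega^+$.
\end{proposition}

\begin{proof}
Let $a=1/(24(n+1))$ and normalize to $P=\overline B_1\times[0,3a]$. Brakke's test function $\phi=(\frac34-|x|^2-2(n+1)t)_+^3$ satisfies \eqref{eq:sub}, and it is at least $4^{-3}$ on $B_{1/2}\times[0,3a]$. For small $\eps$ we can choose $t_*\in(0,a)$ such that $J$ and $\int_{B_1}(c_0-G(u(\cdot,t_*)))$ are at most $C\eta_0$. If $\eta_0$ is small, \eqref{eq:freeB} shows that $|z(\cdot,2a)|>\frac12$ on $B_{1/2}$. By \eqref{eq:freeA} and the Cauchy--Schwarz inequality,
\[
\int_{B_{1/2}}|G(z(\cdot,2a))-G(u(\cdot,t_*))|\le C\eta_0+o(1).
\]
So the sign of $z(\cdot,2a)$ on $B_{1/2}$ is positive. As $u\ge z$ and $u$ increases in time, $u\ge\frac12$ on $B_{1/2}\times[2a,T)$.
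\end{proof}

We next pass to the limit in Proposition \ref{prop:comp}(a). For a function $\varphi(x',t)$ let
\[
\omega_\varphi=\sqrt{1+|\nabla\varphi|^2},\qquad \A^\pm(\varphi)=\Big(\frac{\partial_t\varphi}{\omega_\varphi}\mp\dv\frac{\nabla\varphi}{\omega_\varphi}\Big)^2\omega_\varphi .
\]
This is $(v\mp H)^2$ times the area element of the graph.

\begin{proposition}\label{prop:graph}
Let $Z=\{(x',t)\in D,\ |y|<l\}\Subset Q_T$, where $D$ is a parabolic cylinder. Let $\varphi\in C^\infty(\overline D)$ and $\kappa>0$ satisfy $-l<\varphi<l-\kappa$ and $\partial Z\cap\{y\le\varphi+\kappa\}\subset\Omega^+$. Then
\begin{equation}\label{eq:graph}
\alpha^+(Z\cap\{y<\varphi\})\le\frac{c_0}\kappa\int_{Z\cap\{\varphi<y<\varphi+\kappa\}}(1-\chi)\,\A^+(\varphi)\,dx\,dt .
\end{equation}
\end{proposition}

\begin{proof}
Extend $\varphi$ smoothly. Let $d$ be a smooth function with the sign of $\varphi-y$ which, near the graph, is the signed distance from the graph of $\varphi(\cdot,t)$. Choose $\zeta\in C_c^\infty(Z)$ with $\zeta=1$ near the compact set $(\overline Z\cap\{y\le\varphi+\kappa\})\setminus\Omega^+$. For $0<s<\kappa$ put $d_s(x',y,t)=d(x',y-s,t)$ and
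\[
w_s=\tanh(d_s/\eps)+\eps^2(2\zeta-1).
\]
Near $\partial Z\cap\{y\le\varphi+\kappa\}$ we have $u>1-\eps^2>w_s$ by Lemma \ref{lem:basic}. On the rest of $\partial Z$ we have $w_s<-1$. So Proposition \ref{prop:comp}(a) applies for small $\eps$. On compact subsets of $\{y<\varphi,\ \zeta=1\}$ we have $w_s>1>u$, and $\alpha^+$ vanishes on $\Omega^+$. Hence, averaging in $s$, we get for every $b\in(0,1)$
\[
\alpha^+(Z\cap\{y<\varphi\})\le\liminf_{\eps\to0}\frac1\kappa\int_0^\kappa\!\!\int_Z\eps(L^+w_s)^2\big(\mathbf 1_{\{u\le1-b\}}+\mathbf 1_{\{w_s>1-b\}}\big)\,dx\,dt\,ds .
\]
Now $L^+w_s=\eps^{-1}\tanh'(d_s/\eps)(\partial_td_s-\Delta d_s)+O(1)$. On the graph, $\partial_td-\Delta d=v-H$ and $|\partial_yd|=1/\omega_\varphi$. Also $\int_\R(\tanh')^2=c_0$. Therefore $\int_0^\kappa\eps(L^+w_s)^2ds$ is uniformly bounded and converges almost everywhere to $c_0\A^+(\varphi)\mathbf 1_{\{\varphi<y<\varphi+\kappa\}}$. Since $\mathbf 1_{\{u\le1-b\}}\to1-\chi$ in $L^1$, the first term converges to the right-hand side of \eqref{eq:graph}. The second is at most $Cb+o(1)$. Let $b\to0$.
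\end{proof}

\section{Improvement of flatness}\label{sec:flat}
\begin{definition}
Let $X_0=(x_0,t_0)\in\Gamma$ and $Z_r(X_0,\nu)\subset Q_T$. The limit is \emph{$\delta$-flat} in this cylinder if
\[
Z_r(X_0,\nu)\cap\{\pm(x-x_0)\cdot\nu<-\delta r\}\subset\Omega^\pm\qquad\text{and}\qquad\mu(Z_r(X_0,\nu))\le2c_0|D_r| .
\]
\end{definition}

\begin{proposition}\label{prop:blowup}
Consider a sequence of sharp interface limits, indexed by $k$ and possibly on different tori, that are $\delta_k$-flat in $Z_1$ with $\delta_k\to0$. Then for all $\rho<1$ and $\eta>0$:
\begin{enumerate}
\item[(a)] $(\alpha_k^++\alpha_k^-)(Z_\rho)\le C(n,\rho)\,\delta_k^2$ for large $k$.
\item[(b)] $\mu_k\to c_0(\Ha^n\lfloor\{y=0\})\otimes dt$ in $Z_1$.
\item[(c)] Along a subsequence there is a smooth function $h:D_1\to[-1,1]$, independent of $\rho$ and $\eta$, with $\partial_t^2h=\Delta^2h$ and
$Z_\rho\cap\{\pm(y/\delta_k-h)<-\eta\}\subset\Omega_k^\pm$ for large $k$.
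\end{enumerate}
\end{proposition}

\begin{proof}
We write $\delta=\delta_k$ and pass to subsequences freely. By \emph{stretching} we mean the change of variable $Y=y/\delta$, with measures being pushed forward.

\emph{Step 1: the action.} Let $\rho<\rho'<1$, and let $\varphi_0$ be smooth with $\varphi_0=2$ on $D_\rho$ and $\varphi_0=-2$ on $\partial D_{\rho'}$. Proposition \ref{prop:graph} with $\varphi=\delta\varphi_0$, $\kappa=\delta/2$ and $l=\frac12$ gives $\alpha_k^+(Z_\rho)\le C\delta^2$. Reflection gives the same bound for $\alpha_k^-$. This proves (a).

\emph{Step 2: the tilt.} For each $k$ we select a member $u$ of the $k$-th sequence, with $\eps=\eps_k\le\delta^2$. By Lemma \ref{lem:basic} we can take $\eps_k$ so small that in $Z_{1-1/k}$
\[
\int\xi_++\int|G(u)-c_0\chi_k|\le\delta^3,\qquad (1-|u|)+e+\eps(L^+u)^2+\eps(L^-u)^2\le\delta^6\ \text{ for }|y|\ge2\delta .
\]
We also require that, after stretching, $e\,dx\,dt-\mu_k$ and $\delta^{-2}(\eps(L^\pm u)^2dx\,dt-\alpha_k^\pm)$ tend weakly to zero. In Steps 2--4, integrals in $y$ run over $(-\frac12,\frac12)$. The region $|y|\ge2\delta$ and the boundary terms contribute $o(\delta^2)$.

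For $\zeta\in C_c^\infty(D_1)$ we test $\dv\ST=-f\nabla u$ with the vertical vector field of size $y\zeta^2$. This gives
\[
\int\zeta^2(\eps|\nabla'u|^2-\xi)=\int y\,\partial_yu\,\big(2\eps\zeta\nabla'u\cdot\nabla\zeta-\zeta^2f\big)+o(\delta^2).
\]
Since effectively $|y|\le2\delta$, Young's inequality and Step 1 yield
\begin{equation}\label{eq:tilt}
\int\zeta^2\big(\eps|\nabla'u|^2+|\xi|+\eps(\partial_tu)^2+f^2/\eps\big)\le C_\zeta\,\delta^2 .
\end{equation}

\emph{Step 3: multiplicity one.} Let $m(x',t)=\int e\,dy$. We integrate \eqref{eq:ident} in $y$ and use \eqref{eq:tilt}. With $\nabla$, $\dv$ and $\Delta$ referring, in this step only, to the $n+1$ variables $(x',t)$, we obtain
\[
\nabla m=\dv\mathsf F+\mathsf G,\qquad \mathsf F,\mathsf G\to0\ \text{ in }L^1_\loc(D_1).
\]
So $m$ converges weakly to a constant $\bar m$, and $\bar m\le2c_0$ by flatness. As in Allard's constancy lemma \cite{All}, the convergence holds in measure on $D_{1/2}$. Indeed, if $\zeta=1$ near $\overline D_{1/2}$, then
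\[
\zeta(m-\bar m)=\Delta^{-1}\dv\big((m-\bar m)\nabla\zeta+\dv(\zeta\mathsf F)+(\zeta\mathsf G-\mathsf F\nabla\zeta)\big).
\]
On $D_{1/2}$ the first term tends to zero uniformly and the third in $L^1$. The second tends to zero in measure by the weak type $(1,1)$ estimate for singular integrals.

Fix a small $b>0$. By \eqref{eq:tilt}, Lemma \ref{lem:tail} and Chebyshev's inequality there are points $(x'_k,t_k)\in D_{1/2}$ at which
\[
m\to\bar m,\qquad\int(\eps|\nabla'u|^2+|\xi|)\,dy\to0,\qquad\int_{\{|u|>1-b\}}e\,dy\le Cb .
\]
We count transitions on these vertical lines, as in \cite{HT}. Let $\tilde u(s)=u(x'_k,\eps s,t_k)$. The function $(\tilde u')^2-2W(\tilde u)$ tends to zero in $L^1$ and is uniformly Lipschitz by \eqref{eq:Ck}, so it tends to zero uniformly. For large $k$, every component of $\{|\tilde u|\le1-b\}$ is therefore a monotone passage between $1-b$ and $b-1$. The number $N$ of passages is odd. Since
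\[
0\le\tfrac12(\tilde u')^2+W(\tilde u)-|G(\tilde u)'|\le\tfrac12|(\tilde u')^2-2W(\tilde u)|,
\]
we get $m=N(G(1-b)-G(b-1))+O(b)+o(1)$ at these points. As $\bar m\le2c_0$, this forces $N=1$. Letting $b\to0$ we find $\bar m=c_0$, which proves (b).

\emph{Step 4: the limiting height.} Put $\beta=\sqrt\eps\,\partial_yu+\sqrt{2W(u)/\eps}$. Then $\beta^2\le2e+2\partial_yG(u)$, so $\int\beta^2dy\le2m-2c_0+o(1)$. By Step 3, $\beta\to0$ in $L^2_\loc$. Together with \eqref{eq:tilt}, this shows that $e$, $\eps(\partial_yu)^2$ and $-\partial_yG(u)$ differ by terms that vanish in $L^1_\loc$.

By \eqref{eq:tilt} the stretched functions $G(u)/c_0$ are bounded in $BV_\loc$. Their limit is also the limit of the stretched $\chi_k$. It is a characteristic function that is nonincreasing in $Y$, so it equals $\mathbf 1_{\{Y<h(x',t)\}}$ for some $h$ with $|h|\le1$. Consequently the stretched versions of $\mu_k$ and of $\eps(\partial_yu)^2dx\,dt$ converge to the measure $\tilde\mu$ that is obtained by lifting $c_0\,dx'dt$ to the graph of $h$.

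Let $\tilde\alpha$ be the limit of the stretched measures $\delta^{-2}\alpha_k^+$. By the Cauchy--Schwarz inequality, the stretched measures $-\delta^{-1}\eps\,\partial_yu\,L^+u\,dx\,dt$ converge to $g\tilde\mu$ for a function $g\in L^2_\loc(D_1)$ with
\begin{equation}\label{eq:lower}
g^2\tilde\mu\le\tilde\alpha .
\end{equation}
For $\phi\in C_c^\infty(D_1)$ we use \eqref{eq:ident}, the identity $-\eps\,\partial_yu=\sqrt{2W(u)}-\sqrt\eps\beta$, and \eqref{eq:tilt} to compute
\begin{align*}
-\frac1\delta\int\phi\,\eps\,\partial_yu\,L^+u&=-\frac1\delta\int\eps\,\partial_yu\,\big(\phi\,\partial_tu+\nabla'u\cdot\nabla\phi\big)+o(1)\\
&=\frac1\delta\int\big(\phi\,\partial_tG(u)+\nabla'G(u)\cdot\nabla\phi\big)+o(1)\ \longrightarrow\ -c_0\int h\,(\partial_t\phi+\Delta\phi).
\end{align*}
Thus $g=\partial_th-\Delta h$ in the sense of distributions.

\emph{Step 5: the linearized equation.} Let $D=D_\rho$ and let $\varphi\in C^\infty(\overline D)$ satisfy $\varphi<-1$ on $\partial D$. We apply \eqref{eq:graph} with $\delta\varphi$ and $\delta\kappa$, divide by $\delta^2$, and let first $k\to\infty$ and then $\kappa\to0$. By \eqref{eq:lower},
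\[
\int_{D\cap\{h<\varphi\}}g^2\le\int_{D\cap\{h\le\varphi\}}(\partial_t\varphi-\Delta\varphi)^2 .
\]
Let $0\le\phi\in C_c^\infty(D)$, and let $\zeta\ge0$ be smooth with $\zeta=0$ on $\spt\phi$ and $\zeta=1$ on $\partial D$. We insert $\varphi=h_j+s\phi-\sigma-3\zeta$, where $h_j$ are mollifications of $h$ and $s,\sigma>0$. Letting $j\to\infty$ and then $\sigma\to0$ gives
\[
\int_{\{\phi>0\}}g^2\le\int_{\{\phi>0\}}\big(g+s(\partial_t\phi-\Delta\phi)\big)^2 .
\]
Hence $\int g(\partial_t\phi-\Delta\phi)\ge0$, that is, $(\partial_t^2-\Delta^2)h\le0$. Reflection, combined with $y\mapsto-y$, replaces $h$ by $-h(x',-t)$ and yields the opposite inequality. So $(\partial_t+\Delta)(\partial_t-\Delta)h=0$. Both factors are hypoelliptic. Therefore $h$ is smooth and its derivatives are bounded by dimensional constants on $D_{1/2}$.

\emph{Step 6: uniform convergence.} We use the monotonicity formula with a weight that depends on the height; compare \cite{KT,DGS}. Fix $(x'_0,t_0)\in D_1$ and $\eta\in(0,1)$, and put $\ell=h(x'_0,t_0)-\eta$. Choose $\sigma>0$ such that $h\ge\ell$ on $(x'_0,t_0)+\overline D_\sigma\subset D_1$. Let $\Lambda=5/\sigma^2$, and choose $\tau>0$ with $3\tau\le\sigma^2$ and $4n\Lambda\tau\le\eta$. On $U=\{|x'-x'_0|<\sigma,\ |y|<\frac12\}$ and $I=[t_0-3\tau,t_0]$ define
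\[
\psi=\ell-Y-\Lambda\big(|x'-x'_0|^2+2n(t-t_0+3\tau)\big),\qquad\phi=\psi_+^3\,\zeta(Y).
\]
Here $0\le\zeta\le1$ is smooth, with $\zeta=1$ for $Y\ge-2$ and $\zeta=0$ for $Y\le-3$. Then $\phi$ has compact support in $U\times I$ and satisfies \eqref{eq:sub} for $Y>-2$. It also vanishes on the graph of $h$. By Step 4, $\int_{U\times I}\phi\,d\mu_k\to0$.

We now fix a large $k$ and let $\eps\to0$ along the $k$-th sequence. Choose $t_*\in(t_0-3\tau,t_0-2\tau)$ such that $J\le\tau^{-1}\int_{U\times I}\phi\,d\mu_k+o(1)$, and let $z$ be the free solution. Consider
\[
w=\theta-\eps^2,\qquad\theta=\tanh\big(\eps^{-1}(-\tfrac32\delta-y-\sqrt\eps\,(t-t_*))\big).
\]
We have $L^+w=-\eps^{-1/2}(1-\theta^2)-W''(\theta)+O(\eps^2)\le0$ for small $\eps$. By flatness and Lemma \ref{lem:basic}, $w\le u$ on the parabolic boundary. Hence $z\ge w$, and in particular $z\ge1-2\eps^2$ for $Y\le-\frac74$. Interpolation with $|\nabla^2z|\le C\eps^{-2}$ gives $e(z)\le C\eps$ on $\spt\phi\cap\{Y\le-2\}$. So Lemma \ref{lem:free} applies.

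At time $t_0-\tau$ we have $\phi\ge\eta^3$ on the set
\[
\{\Lambda|x'-x'_0|^2\le\eta,\ -2\le Y\le\ell-3\eta\}.
\]
If $k$ is large and $\eps$ is small, \eqref{eq:freeB} shows that $|z|>\frac12$ there. This set is connected (or empty) and $z>0$ on its lower face, so $u\ge z>\frac12$ on it. By monotonicity the same holds at all later times. Thus, over a neighborhood of $(x'_0,t_0)$ that does not depend on $k$, all points with $Y<h(x'_0,t_0)-4\eta$ belong to $\Omega_k^+$ for large $k$. A covering argument and reflection complete the proof of (c).
\end{proof}

\begin{corollary}\label{cor:improve}
There are constants $\delta_0,\lambda\in(0,\frac14)$ and $C$, depending only on $n$, with the following property. If the limit is $\delta$-flat in $Z_r(X,\nu)$ with $\delta\le\delta_0$, then
\begin{enumerate}
\item[(a)] $(\alpha^++\alpha^-)(Z_{r/2}(X,\nu))\le C\delta^2r^n$,
\item[(b)] it is $8\delta$-flat in $Z_{r/4}(X_1,\nu)$ for every $X_1\in\Gamma\cap Z_{r/4}(X,\nu)$,
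\item[(c)] it is $\lambda^{3/4}\delta$-flat in $Z_{\lambda r}(X,\nu')$ for a unit vector $\nu'$ with $|\nu'-\nu|\le C\delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
Otherwise we rescale a sequence of counterexamples with $\delta_k\to0$ and apply Proposition \ref{prop:blowup}. Part (a) of the proposition gives (a), and part (b) gives the mass bounds required in (b) and (c). Since $0\in\Gamma_k$, we have $h(0,0)=0$. Hence $|h-\nabla h(0,0)\cdot x'|\le C\lambda^2\le\frac12\lambda^{7/4}$ on $D_{2\lambda}$, if $\lambda$ is small. So (c) holds for large $k$ with $\nu'$ parallel to $(-\delta_k\nabla h(0,0),1)$.
\end{proof}

\section{Smoothness and the Euler--Lagrange equation}\label{sec:smooth}
\begin{theorem}\label{thm:eps}
There is $\delta_1=\delta_1(n)>0$ such that the following holds. If a sharp interface limit is $\delta_1$-flat in $Z_r(X,\nu)$, then $\Gamma$ is smooth near $X$, and the assertions (ii) and (iii) of Theorem \ref{thm:main} hold in a neighborhood of $X$.
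\end{theorem}

\begin{proof}
We normalize the cylinder to $Z_1$ and take $\delta_1\le\delta_0/8$ small. All statements below refer to a small neighborhood of the origin.

\emph{Step 1: a graph of multiplicity one.} We iterate Corollary \ref{cor:improve} at each $X_1\in\Gamma$. The limit is then $C\delta_1r_j^{3/4}$-flat about $X_1$ at the scales $r_j=\lambda^j/4$, with axes that converge geometrically. Every vertical segment meets $\Gamma$, because $\Omega^\pm$ are open and disjoint. As usual, it follows that $\Gamma$ is the graph of a function $h\in C^{1+3/4}$, with $\Omega^+$ below and $\Omega^-$ above. Moreover
\begin{equation}\label{eq:morrey0}
(\alpha^++\alpha^-)(Z_r(X_1,\nu))\le Cr^{n+3/2}\qquad\text{for all small }r.
\end{equation}
By Proposition \ref{prop:blowup}(b), the rescalings of $\mu$ at $X_1$ by the factors $1/r_j$ converge to $c_0$ times the area measure of the static tangent plane. So the projection of $\mu$ to the $(x',t)$-space has finite upper density everywhere, and density $c_0\omega$ along these scales, where $\omega=\omega_h$. Therefore $\mu=c_0(\Ha^n\lfloor\Gamma_t)\otimes dt$.

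\emph{Step 2: velocity and curvature.} Let $\nu_h=(-\nabla h,1)/\omega$, regarded as a continuous function of $(x,t)$. Since $\nabla G(u)\to c_0\nabla\chi=-\nu_h\mu$, we have
\[
\big|\sqrt\eps\nabla u+\sqrt{2W(u)/\eps}\,\nu_h\big|^2=2e+2\nabla G(u)\cdot\nu_h\to0\qquad\text{in }L^1_\loc .
\]
Hence $2W(u)/\eps\to\mu$ and $\eps\nabla u\otimes\nabla u\to\nu_h\otimes\nu_h\,\mu$. By the Cauchy--Schwarz inequality, along a subsequence $\sqrt{2W(u)}\,L^\pm u\to g^\pm\mu$ with
\begin{equation}\label{eq:lower2}
g^\pm\ge0,\qquad(g^\pm)^2\mu\le\alpha^\pm .
\end{equation}
Write $g^\pm=v\mp H$, so that $v\ge|H|$. From $\partial_tG(u)\to c_0\partial_t\chi$ we get $v=\partial_th/\omega$. Passing to the limit in $\int f\,\partial_yu\,\phi=\int\eps\,\partial_yu\nabla'u\cdot\nabla\phi+o(1)$, for $\phi=\phi(x',t)$, we get $H=\dv(\nabla h/\omega)$ in the weak sense. Difference quotients give $\nabla^2h\in L^2$ and
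\[
\int_{D_r}|\nabla^2h|^2\le C\int_{D_{2r}}\big(H^2+r^{-2}|\nabla h-\nabla h(0)|^2\big),
\]
and similarly about other centers. With \eqref{eq:morrey0}, for all small cylinders $D$ of radius $r$,
\begin{equation}\label{eq:morrey}
\int_D\big((\partial_th)^2+|\nabla^2h|^2\big)\le Cr^{n+3/2}.
\end{equation}

\emph{Step 3: stationarity.} Let $0\le\phi\in C_c^\infty(D)$, and let $s,\sigma>0$ be small. We apply \eqref{eq:graph} to $\varphi=h_j+s\phi-\sigma$, where $h_j$ are mollifications of $h$. We let $\kappa\to0$, $j\to\infty$ and $\sigma\to0$, in this order. With \eqref{eq:lower2} we obtain
\[
c_0\int_{\{\phi>0\}}\A^+(h)\le\alpha^+(\{\phi>0\})\le c_0\int_{\{\phi>0\}}\A^+(h+s\phi).
\]
Letting $s\to0$ shows that $\alpha^+=(v-H)^2\mu$. It also shows that the first variation of $\int\A^+$ at $h$ in the direction $\phi$ is nonnegative. By reflection, $\alpha^-=(v+H)^2\mu$, and the first variation of $\int\A^-$ in the direction $\phi$ is nonpositive. The two variations agree, because
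\[
\A^+(h)-\A^-(h)=4\partial_t\omega-4\dv(\partial_th\nabla h/\omega)
\]
is a null Lagrangian. So both vanish, for $\phi\ge0$ and hence for all test functions.

\emph{Step 4: higher regularity.} Let $a^{ij}=\delta_{ij}-\partial_ih\,\partial_jh/\omega^2\in C^{3/4}$ and $g=g^+$. The definition of $g$ and the stationarity of $\int\A^+$ give the system
\begin{equation}\label{eq:system}
\partial_th-a^{ij}\partial_{ij}h=\omega g,\qquad\partial_tg+\partial_{ij}(a^{ij}g)=\dv B .
\end{equation}
Here $B$ is a quadratic form in $(\partial_th,\nabla^2h)$ whose coefficients are smooth functions of $\nabla h$.

On a small cylinder $D$ of radius $r$, let $a_0^{ij}$ be the value of $a^{ij}$ at the center. Let $g_1$ and $g_2$ be the potentials of $\partial_{ij}((a_0^{ij}-a^{ij})g\mathbf 1_D)$ and of $\dv(B\mathbf 1_D)$ for the operator $\partial_t+a_0^{ij}\partial_{ij}$. By Plancherel's theorem and \eqref{eq:morrey}, $\int g_1^2\le Cr^{n+3}$. The gradient of the fundamental solution is bounded by $C\operatorname{dist}^{-n-1}$. Summing \eqref{eq:morrey} over dyadic annuli therefore gives $|g_2|\le Cr^{1/2}$ on $D$. The remainder $g-g_1-g_2$ solves the homogeneous equation in $D$. For the concentric cylinder $D'$ of radius $\rho\le r$ we deduce
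\[
\min_c\int_{D'}|g-c|^2\le C\Big(\frac\rho r\Big)^{n+4}\min_c\int_D|g-c|^2+Cr^{n+3}.
\]
Campanato's iteration yields $g\in C^{1/2}$, and the first equation in \eqref{eq:system} gives $h\in C^{2+1/2}$.

The second equation can now be written as
\[
\partial_tg+\partial_i(a^{ij}\partial_jg)=\partial_i(B^i-g\,\partial_ja^{ij}).
\]
Mollification in $x'$ and Friedrichs' commutator lemma show that $\nabla g\in L^2_\loc$, so $g$ is a weak solution. If $h\in C^{k+1/2}$ with $k\ge2$, the vector field on the right is in $C^{k-3/2}$. Schauder estimates give $g\in C^{k-1/2}$ and then $h\in C^{k+3/2}$. Hence $h$ is smooth. It is stationary for $\frac12\int(\A^++\A^-)=\int\!\!\int(v^2+H^2)$ under compactly supported variations. By the first variation formula in \cite[Section 4]{MaR}, this is \eqref{eq:EL}.
\end{proof}

\section{The size of the singular set}\label{sec:sing}
We call $X\in\Gamma$ \emph{regular} if the limit is $\delta_1$-flat in some cylinder centered at $X$, and \emph{singular} otherwise. Let $\TT\setminus K$ be the set of points that have a neighborhood $B$ with two properties: there is no singular point in $B\times(0,T)$, and $B\times(0,\kappa)\subset\Omega^-$, $B\times(T-\kappa,T)\subset\Omega^+$ for some $\kappa>0$. Then $K$ is closed.

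Flatness includes a bound on the multiplicity, which a small action near one point of space-time does not provide. We obtain this bound from the measure $\bar\alpha$, which records the action spent in a ball at all times.

\begin{proposition}\label{prop:small}
For every $\sigma>0$ there is $\eta=\eta(n,\sigma)>0$ such that $r^2\le\eta T$ and $\bar\alpha(B_{2r}(x))\le\eta r^n$ imply $\Ha^n_\infty(K\cap\overline B_{r/2}(x))\le\sigma r^n$.
\end{proposition}

\begin{proof}
Otherwise, rescaling gives sharp interface limits with
\[
T_k\to\infty,\qquad\bar\alpha_k(B_2)\to0,\qquad\Ha^n_\infty(K_k\cap\overline B_{1/2})>\sigma .
\]
We extend all paths by the pure phases to times outside $[0,T_k]$.

\emph{Step 1: limits of time slices.} Let $t_k\in[0,T_k]$ be arbitrary. We claim that along a subsequence there is a perimeter minimizer $F$ in $B_{3/2}$ such that, locally in $B_{3/2}\times\R$,
\begin{equation}\label{eq:slices}
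\chi_k(\cdot,t_k+s)\to\mathbf 1_F\ \text{ in }L^1\text{ for every }s,\qquad\mu_k(\cdot,t_k+\cdot)\to c_0|\nabla\mathbf 1_F|\otimes ds .
\end{equation}
Choose $u_k$ in the $k$-th sequence with $\eps_k\to0$ so fast that it suffices to prove \eqref{eq:slices} for $G(u_k)/c_0$ and $e(u_k)$, and such that $\int_{B_{3/2}\times(0,T_k)}\eps_k(\partial_tu_k)^2\to0$. By Proposition \ref{prop:comp}(b), the slices $u_k(\cdot,t_k+s)$ are almost minimizers in the sense of Lemma \ref{lem:MM}, uniformly in $s$. In particular their energies are locally uniformly bounded. The Cauchy--Schwarz inequality then shows that $\partial_tG(u_k)\to0$ in $L^1$, locally in space and on time intervals of bounded length. So all these slices have the same limit $F$. Lemma \ref{lem:MM} and dominated convergence give \eqref{eq:slices}.

\emph{Step 2: singular points accumulate at singular points.} For $t_k=3$ the choice $s=-3$ shows that $F$ is empty. By the reflected form of Proposition \ref{prop:clear}, $B_1\times(0,3]\subset\Omega_k^-$ for large $k$. Likewise $B_1\times[T_k-3,T_k)\subset\Omega_k^+$. Hence every point of $K_k\cap\overline B_{1/2}$ is a limit of projections of singular points, and these have times in $[3,T_k-3]$.

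Let $(x_k,t_k)$ be such singular points, with $x_k\to x_\infty\in\overline B_{1/2}$, and let $F$ be as in Step 1. By \eqref{eq:slices} and Proposition \ref{prop:clear}, if $S\subset B_1$ is compact and lies in the interior of $F$, then $S\times[t_k-1,t_k+1]\subset\Omega_k^+$ for large $k$. The same holds for the exterior of $F$ and $\Omega_k^-$. In particular $x_\infty\in\partial F$.

Suppose that $\partial F$ is smooth near $x_\infty$, with outer normal $\nu$. For small $\rho$, the set $\partial F\cap B_{2\rho}(x_\infty)$ lies within distance $\delta_1\rho/2$ of its tangent plane, and its area in the cylinder of radius $\rho$ is close to that of the disc. By the preceding paragraph and \eqref{eq:slices}, the $k$-th limit is then $\delta_1$-flat in $Z_\rho((x_k,t_k),\nu)$ for large $k$. This is impossible at a singular point. So $x_\infty\in\sing\partial F$.

\emph{Step 3: the limits are nested.} For each $k$ the sets $\{\chi_k(\cdot,t)=1\}\cap B_1$ increase continuously from $\emptyset$ to $B_1$. We parametrize them by their volume $a\in[0,|B_1|]$. The parametrizations are isometries into $L^1(B_1)$, and they are pointwise precompact by Step 1. So a subsequence converges uniformly to a nested family $(F_a)$ of perimeter minimizers in $B_1$. Every limit $F$ in Step 1 agrees in $B_1$ with some $F_a$.

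Passing to a further subsequence, $K_k\cap\overline B_{1/2}$ converges in the Hausdorff distance to a compact set $K_\infty$ with $\Ha^n_\infty(K_\infty)\ge\sigma$. By Step 2, $K_\infty\subset\bigcup_a\sing\partial F_a$. This contradicts Lemma \ref{lem:nested}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assertions (i)--(iii) follow from the definition of $K$ and Theorem \ref{thm:eps}. Choose $\sigma=2^{-2n-1}|B_1^n|$, where $B_1^n$ is the unit ball of $\R^n$, and let $\eta$ be given by Proposition \ref{prop:small}. The set
\[
K_0=\{x\in\TT:\limsup_{r\to0}r^{-n}\bar\alpha(B_{2r}(x))\ge\eta\}
\]
satisfies $\Ha^n(K_0)\le C(n)\bar\alpha(\TT)$ by \cite[Theorem 3.2]{Sim83}. At every point outside $K_0$, the upper $\Ha^n_\infty$-density of $K$ is at most $2^{-n-1}$. By \eqref{eq:density}, $\Ha^n(K\setminus K_0)=0$. This proves the bound on $\Ha^n(K)$.

For \eqref{eq:formula} it remains to show that $\alpha^\pm$ have no mass on $(\TT\setminus K)\times\{0,T\}$. By reflection it suffices to consider $t=0$. Let $B\times(0,\kappa)\subset\Omega^-$, and let $\zeta$ be a cut-off function with compact support in $B\times[0,\kappa)$. By Lemma \ref{lem:basic} and monotonicity in time, $u\to-1$ uniformly on $\spt\zeta$. Thus $W''(u)\ge1$ there. Testing \eqref{eq:adjoint} with $\zeta^2p$ gives $\int\zeta^2\eps(L^+u)^2\le C\eps^2m_\eps$. By \eqref{eq:ident},
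\[
\int\zeta^2\eps\big((L^+u)^2-(L^-u)^2\big)=4\int\big(\eps\,\partial_tu\nabla u\cdot\nabla\zeta^2-e\,\partial_t\zeta^2\big).
\]
The right-hand side tends to zero, because $\mu$ vanishes on $\Omega^-$ and on $\{t=0\}$. Hence $\int\zeta^2d\alpha^\pm=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:arrival}]
By Theorem \ref{thm:main}(i), the projection $\Gamma\cap\mathcal U\to\TT\setminus K$ is smooth, proper and onto. Its regular values form an open set $O$, which has full measure by Sard's theorem. By monotonicity in time, each fiber is an interval. Over $O$ the fibers are also discrete, so they consist of a single time $\tau(x)$. The function $\tau$ is smooth, with $|\nabla\tau|=1/v$. The convergence follows from Lemma \ref{lem:basic}.
\end{proof}

\appendix
\section{Results from geometric measure theory}
For a perimeter minimizer $F$ we identify $\partial F$ with $\spt|\nabla\mathbf 1_F|$. We use the standard compactness and regularity theory of minimizers \cite{Sim83}. We also use that the Hausdorff content $\Ha^n_\infty$ is upper semicontinuous under Hausdorff convergence of compact sets, and that every bounded set $S$ satisfies \cite[Theorem 3.6]{Sim83}
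\begin{equation}\label{eq:density}
\limsup_{r\to0}\frac{\Ha^n_\infty(S\cap B_r(x))}{|B_1^n|\,r^n}\ge2^{-n}\qquad\text{for $\Ha^n$-almost every }x\in S .
\end{equation}
The next statement is the standard local form of the Modica--Mortola theorem \cite{Mod87}. Its proof, by the recovery sequence and a cut-off, is not affected by the error $o(1)$.

\begin{lemma}\label{lem:MM}
Let $B$ be a ball, $\eps_k\to0$ and $w_k\in H^1(B;[-1,1])$. Assume that $\int_Be(w_k)\le\int_Be(w)+o(1)$, uniformly over all $w\in H^1(B;[-1,1])$ that agree with $w_k$ near $\partial B$. Then the energies of $w_k$ are bounded on compact subsets of $B$, by a constant that depends only on the subset and on the error. Along a subsequence, $G(w_k)\to c_0\mathbf 1_F$ in $L^1(B)$ and $e(w_k)\,dx\to c_0|\nabla\mathbf 1_F|$ in $B$, where $F$ minimizes perimeter in $B$.
\end{lemma}

For minimizers with disjoint boundaries, Chodosh, Mantoulidis and Schulze \cite{CMS} proved the following lemma with the sharp dimension bound $n-7$. We include a proof of the weaker statement that we need, since our boundaries may meet.

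\begin{lemma}\label{lem:nested}
Let $\mathcal F$ be a family of perimeter minimizers in $B_1\subset\R^{n+1}$ that is totally ordered by inclusion. Then $S=\bigcup_{F\in\mathcal F}\sing\partial F$ satisfies $\Ha^n(S)=0$.
\end{lemma}

\begin{proof}
For $x\in S$ choose $F_x\in\mathcal F$ that is singular at $x$. Its area ratio $\Theta_x(r)$ in $B_r(x)$ decreases to a limit $\Theta_x\ge1+c(n)$ as $r\to0$. Suppose that $\Ha^n(S)>0$. For each $j$ there are then $r_j>0$ and $S_j\subset S\cap B_{1-r_j}$ with $\Ha^n(S_j)>0$ and $\Theta_x(r_j)-\Theta_x\le1/j$ on $S_j$. By \eqref{eq:density} we can rescale a ball of radius at most $r_j/j$ to unit size in such a way that the rescaled part of $S_j$ has content at least $c(n)$. A subsequence of the closures of these sets converges to a compact set $S_\infty$ with $\Ha^n(S_\infty)>0$.

Let $x$ range over a countable dense subset of $S_\infty$. Along a diagonal subsequence, the minimizers that belong to approximating points converge to an entire minimizer whose area ratio about $x$ is constant and larger than one. This limit is $x+C_x$, with $C_x$ a singular minimizing cone. The sets $x+C_x$ are totally ordered. Blowing down shows that the cones $C_x$ are totally ordered as well. Nested minimizers whose boundaries are connected and intersect must coincide \cite{Sim87}. So all $C_x$ are equal to one cone $C$.

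It follows that for any $x,\tilde x\in S_\infty$, one of the vectors $\pm(x-\tilde x)$ lies in the closed convex cone $\mathcal K=\{b:b+C\subset C\}$. The subspace $V=\mathcal K\cap(-\mathcal K)$ consists of the translations that leave $C$ invariant. It is contained in $\sing\partial C$, so $\dim V\le n-2$. The cone $\mathcal K\cap V^\perp$ contains no line, so some linear form is bounded from below by $|b|$ on it. This form is therefore a bi-Lipschitz map from the projection of $S_\infty$ on $V^\perp$ into $\R$. Hence $S_\infty$ has dimension at most $n-1$, a contradiction.
\end{proof}

\end{document}
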